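\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ini}{in}

\title[A superlinear lower bound for unirationality]{A superlinear lower bound for the unirationality of complete intersections in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic $p$ the degree of an equation is refined by its profile, which records how the equation depends on the $q$-th powers of the variables, for $q$ a power of $p$. By a theorem of Cheng, a general complete intersection of $c$ hypersurfaces with a given profile is unirational once the number of variables exceeds a threshold independent of $q$. We prove that this threshold is not linear in $c$: for every reduced non constant profile and large $c$, it is at least $c\exp(\varepsilon(\log c)^{1/4})$. The reason is that, if the number of variables is linear in $c$ and both $c$ and $q$ are large, all the rational curves on the general complete intersection span linear spaces of bounded dimension.

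For $q$-bic equations we also show that the threshold for rational connectedness is linear.
\end{abstract}

\maketitle

\section{Introduction}

Complete intersections become simpler when the number of variables grows and the degrees stay fixed. The classical instance is the theorem of Morin and Predonzan: a general complete intersection with enough variables is unirational (see \cite{PS} for a modern account, and \cite{HMP}, \cite{BR} for smooth hypersurfaces). How many variables are really needed is not known. The constructions start from a linear subspace whose dimension grows with the number $c$ of equations, so they use a number of variables which is more than linear in $c$, already for quadrics. The known obstructions only require a linear number, since they just force the variety to be Fano (see \cite{RW} for positive characteristic).

Let now $k$ be an algebraically closed field of characteristic $p>0$, let $q$ be a power of $p$, and let $\sigma$ raise the coordinates of a vector to the $q$-th power. Given $a=a_0+a_1t+\dots+a_mt^m$ with non negative integer coefficients, an equation has \emph{profile} $a$ if it can be written as
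$$G(x,\sigma x,\dots,\sigma^mx)=0,$$
where $G(x_0,\dots,x_m)$ is homogeneous of degree $a_j$ in the vector variable $x_j$. The profile is \emph{reduced} if $a_0\neq0$. Constant profiles give the usual equations of a given degree. The profile $1+t$ gives the \emph{$q$-bic} equations of \cite{C1}, among which is the Fermat equation of degree $q+1$, whose unirationality was discovered by Shioda \cite{Sh}.

After earlier work by Shimada \cite{S1}, \cite{S2}, Cheng \cite{C2} introduced profiles and extended the theorem of Morin and Predonzan to them. There is a least integer $u_a(c)$ such that, for all $n\geq u_a(c)$ and all $q>\max_ja_j$, the general complete intersection of $c$ hypersurfaces with profile $a$ in $\PP^{n-1}$ is unirational. Cheng views this as evidence that equations with a small profile behave like equations with a small degree, and asks for quantitative forms of this principle. The question of the growth of the threshold is then the same as in the classical case. For a fixed $r$, a number of variables linear in $c$ guarantees the existence of $r$-planes (see \cite[Section 3]{C2}). Does a linear number also suffice for unirationality? As far as we know, this had not been excluded for any profile.\\

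Our purpose is to answer this question in the negative for all the reduced profiles which are not constant.

\begin{theorem}\label{thm intro: threshold}{\rm (See Corollary \ref{cor: threshold})}
Let $a$ be a reduced profile of degree $m\geq1$. There exists $\varepsilon>0$, depending only on $m$, such that for all large $c$
$$u_a(c)\geq c\,\exp\big(\varepsilon(\log c)^{1/4}\big).$$
\end{theorem}

In particular $u_a(c)/c$ grows faster than any power of $\log c$. The case of the constant profiles remains open. The theorem follows from a restriction on all the rational curves, of any degree, on these varieties.

\begin{theorem}\label{thm intro: curves}{\rm (See Theorem \ref{thm: curves})}
Let $a$ be as above and let $L$ be a positive integer. There exists an explicit constant $R=R(m,L)$ with the following property. If $c\geq R$, $n\leq Lc$ and $q$ is large with respect to $a,c,n$, then every rational curve on the general complete intersection of $c$ hypersurfaces with profile $a$ in $\PP^{n-1}$ lies in a linear subspace of dimension less than $R$.
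\end{theorem}

In Section \ref{sec: profiles} we isolate the property of general equations used in the proof: a small linear subspace contains few independent solutions. We call it sparsity.

In Section \ref{sec: ranks} we measure a solution by the dimensions of the spans of its coordinates over various subfields. Sparsity forbids two behaviours. These dimensions cannot grow at a moderate rate along a long chain of subfields (Proposition \ref{prop: chain}), and they cannot have large jumps in opposite directions over two independent subfields (Proposition \ref{prop: grid}). For the first statement we pass from spaces of functions to finite sets by taking initial exponents, as in the theory of Newton--Okounkov bodies \cite{KK}, and then use the compression technique of \cite{BL} and \cite{GT}.

In Section \ref{sec: main} we prove the main results. A rational curve comes with two chains of subfields, the $p^i$-th powers and the functions of small degree, and $\sigma$ acts on the corresponding dimensions in opposite ways. So a curve with a large span would show one of the two forbidden behaviours. Linear dependence over the first chain is a classical tool, see \cite{GV}. The functions of small degree form a field only in the limit $q\to\infty$, which we take by an ultraproduct. This treatment of heights goes back to Robinson and Roquette \cite{RR}, and limits of Frobenius maps are studied in \cite{H}.

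In Section \ref{sec: qbics} we compare unirationality with rational connectedness for $q$-bics. The latter holds as soon as $n\geq16c$ (Proposition \ref{prop: interpolation}), so the two thresholds have different orders of growth.

\section{Complete intersections with a profile and their general members}\label{sec: profiles}

We fix the field $k$ and a profile $a=a_0+\dots+a_mt^m$ with $m\geq1$ and $a_0,a_m>0$. We always assume $q>\max_ja_j$. A \emph{system} is a $c$-tuple $G=(G_1,\dots,G_c)$ of polynomials in $m+1$ vector variables $x_0,\dots,x_m$, each with $n$ coordinates, which are homogeneous of degree $a_j$ in $x_j$. The systems form an affine space, which does not depend on $q$. A system over $k$ defines
$$X_{G,q}=\{G(x,\sigma x,\dots,\sigma^mx)=0\}\subset\PP^{n-1}.$$
A rational curve is the image of a non constant morphism from $\PP^1$. Unirational parametrizations are allowed to be inseparable.

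\begin{proposition}{\rm (See \cite[Introduction and Section 7]{C2})}
There exists an integer $n_0$, depending only on $a$ and $c$, such that $X_{G,q}$ is unirational for $n\geq n_0$ and $G$ general.
\end{proposition}

We need this result only to know that $u_a(c)$ is finite.

\begin{lemma}\label{lemma: smooth}
If $n\geq c+2$ and $G$ is general, then $X_{G,q}$ is a smooth irreducible complete intersection which is not contained in a hyperplane.
\end{lemma}
\begin{proof}
The polynomials with profile $a$ include $uv^{a(q)-1}$ for all linear forms $u,v$. Hence they generate the first order jets at each point of $\PP^{n-1}$, and the usual proof of Bertini's theorem shows that $X_{G,q}$ is smooth of dimension $n-1-c\geq1$. A smooth complete intersection of positive dimension is connected, and its homogeneous ideal is generated by the given equations, which here are not linear.
\end{proof}

A \emph{solution} of $G$ is a tuple of vectors $\xi=(x_0,\dots,x_m)$ with $G(\xi)=0$; no relation among the $x_j$ is required. We denote by $v(\xi)$ the vector of all the monomials of multidegree $(a_0,\dots,a_m)$ evaluated at $\xi$.

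\begin{definition}
Let $\lambda,w$ be positive integers. A system $G$ over a field $F$ is \emph{$(\lambda,w)$-sparse} if, for every algebraically closed field $\Omega\supset F$ and every subspace $A\subset\Omega^n$ with $\dim A\leq w$, the vectors $v(\xi)$, where $\xi\in A^{m+1}$ is a solution of $G$, span a space of dimension at most $\lambda\dim A$.
\end{definition}

\begin{lemma}\label{lemma: sparse}
If $2n\leq\lambda c$ and $2(m+1)w\leq c$, there exists a dense open set $\mathcal U$ of systems, defined over $\mathbb F_p$, whose points over any field are $(\lambda,w)$-sparse.
\end{lemma}
\begin{proof}
Let $1\leq\delta\leq w$ and $\tau=\lambda\delta+1$. The choice of a subspace $A$ of dimension $\delta$ and of $\tau$ tuples $\xi\in A^{m+1}$ depends on at most
$$n\delta+(m+1)w\tau<\frac{c\tau}2+\frac{c\tau}2=c\tau$$
parameters. If the $\tau$ vectors $v(\xi)$ are independent, the vanishing of $G$ on these tuples imposes $c\tau$ independent linear conditions on $G$. So the systems which vanish on some such configuration lie in a proper closed subset. We let $\mathcal U$ be the complement of these finitely many subsets.
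\end{proof}

\section{Ranks of a solution over subfields}\label{sec: ranks}

The Frobenius map plays no role in this section. We fix an algebraically closed field $F$, a $(\lambda,w)$-sparse system $G$ over $F$, and a solution $\xi=(x_0,\dots,x_m)$ over an extension of $F$, with all $x_j\neq0$. All the fields lie in an algebraically closed field $\Omega$, as large as needed.

\subsection{Preliminaries on ranks}
For a vector $x$ and a subfield $E\subset\Omega$, the \emph{rank} $\rk_E(x)$ is the dimension of the $E$-span of the coordinates of $x$. It is also the dimension of the smallest subspace $\langle x\rangle_E$ which contains $x$ and is defined over $E$. If $E(x)$ and $E'$ are linearly disjoint over $E$, then $\rk_{E'}(x)=\rk_E(x)$.

We say that two extensions of $E$ are \emph{free} over $E$ if they are algebraically independent over $E$. Linearly disjoint extensions are free, and the converse holds if $E$ is algebraically closed. We refer to \cite[Chapter VIII]{L} for these notions and for regular extensions.

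\begin{lemma}\label{lemma: tensor rank}
Let $E\supset F$ be algebraically closed. If $\sum_i\rk_E(x_i)\leq w$, then
$$\rk_E(x_0\otimes x_m)\leq\lambda\sum_{i=0}^m\rk_E(x_i).$$
\end{lemma}
\begin{proof}
Let $A=\sum_i\langle x_i\rangle_E$ and let $Z$ be the affine variety over $E$ with generic point $\xi$. The points of $Z(E)$ are solutions of $G$ in $A^{m+1}$. A linear form over $E$ vanishes on $v(\xi)$ if and only if it vanishes on $v(Z(E))$, so $\rk_E(v(\xi))\leq\lambda\dim A$. Since $a_0,a_m>0$, the coordinates of $x_0\otimes x_m$, multiplied by a fixed monomial which is not zero at $\xi$, are coordinates of $v(\xi)$.
\end{proof}

\subsection{A chain of subfields}
We first translate the ranks along a chain into properties of finite sets.

\begin{lemma}\label{lemma: exponents}
Let $\Omega=E_{-1}\supset E_0\supset\dots\supset E_d$ be algebraically closed fields and let $x,y$ be non zero vectors. There exist free abelian groups $\Gamma_0,\dots,\Gamma_d$ of finite rank and finite sets $S,T\subset\Gamma_0\times\dots\times\Gamma_d$ such that
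$$|S|=\rk_{E_d}(x),\qquad |T|=\rk_{E_d}(y),\qquad |S+T|\leq\rk_{E_d}(x\otimes y),$$
and such that, for each $j$, the projection $\Lambda_j$ of $S$ to $\Gamma_j$ satisfies
$$|\Lambda_j|\cdot\rk_{E_{j-1}}(y)\leq\rk_{E_j}(x\otimes y).$$
\end{lemma}
\begin{proof}
Put $E=E_d$ and $z_{-1}=(x,y)$. For $j=0,\dots,d$, let $z_j$ be the tuple of the coefficients of a finite set of generators of the ideal of $(z_{-1},\dots,z_{j-1})$ over $E_j$. Put $F_j=E(z_j,\dots,z_d)$. Then $F_{-1}$ and $E_j$ are linearly disjoint over $F_j$. So the extensions $F_{-1}/F_j$ are regular, and the ranks of $x$, $y$, $x\otimes y$ over $F_j$ and over $E_j$ coincide. The $F_j$ are the function fields of a tower of smooth morphisms
$$Z_{-1}\to Z_0\to\dots\to Z_d=\operatorname{Spec}E.$$
Choose a general point of $Z_{-1}(E)$ and let $Y_j$ be the fibre of $Z_{-1}\to Z_j$ through it. Let $u$ be any of $x$, $y$, $x\otimes y$. We may assume that $Y_j$ is irreducible and that the coordinates of $u$ are regular at the point. Among them we choose a basis $u_1,\dots,u_r$ of their $F_j$-span. We may also assume that the $u_i$ remain linearly independent over $E$ on $Y_j$, and that the other coordinates are combinations of the $u_i$ with coefficients in $F_j$ regular at the point.

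Take local coordinates at the point, divided in blocks numbered $0,\dots,d$, such that the blocks with index greater than $j$ are local coordinates on $Z_j$. Let $\Gamma_j$ be the group of the exponents of block $j$. We order the exponents lexicographically, comparing first the blocks with larger index, and we denote by $\ini(h)$ the least exponent of a non zero power series $h$. Restricting to $Y_j$ means setting equal to zero the blocks with index greater than $j$.

Let $S_j(u)$ be the set of the exponents $\ini(h|_{Y_j})$, where $h$ is an $E$-linear combination of the coordinates of $u$ which is not zero on $Y_j$. By Gaussian elimination $|S_j(u)|=\rk_{E_j}(u)$. By the choice of the order,
$$S_{j-1}(u)\subset S_j(u),\qquad S_j(x)+S_j(y)\subset S_j(x\otimes y).$$
Moreover the projection of $S_d(u)$ to $\Gamma_0\times\dots\times\Gamma_j$ is contained in $S_j(u)$. Indeed, write $h=\sum\varphi_iu_i$, where the $\varphi_i$ are power series in the blocks with index greater than $j$. Let $\gamma$ be the least exponent which appears in some $\varphi_i$, and let $c_i$ be its coefficient in $\varphi_i$. Then $\sum c_iu_i|_{Y_j}\neq0$ and $\ini(h)=\gamma+\ini(\sum c_iu_i|_{Y_j})$.

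We take $S=S_d(x)$ and $T=S_d(y)$. The first three assertions are clear. For the last one, $S_j(x)$ contains $|\Lambda_j|$ elements with distinct components in $\Gamma_j$. The translates of $S_{j-1}(y)$ by these elements are disjoint subsets of $S_j(x\otimes y)$.
\end{proof}

\begin{lemma}\label{lemma: compression}
Let $\Gamma_0,\dots,\Gamma_d$ be free abelian groups and let $S\subset\Gamma_0\times\dots\times\Gamma_d$ be a finite non empty set, whose projection to each factor has at most $M$ elements. If $|S+S|\leq2^b|S|$ with $b\in\N$, then $|S|\leq2\big((d+1)M\big)^{b+1}$.
\end{lemma}
\begin{proof}
By applying homomorphisms $\Gamma_j\to\Z$ which are injective on the projections of $S$, we may assume $\Gamma_j=\Z$. The compression of $S$ in the direction $j$ replaces the intersection of $S$ with each line parallel to the $j$-th axis by the initial segment $\{0,1,\dots\}$ of that line with the same cardinality. It preserves $|S|$ and the hypothesis on the projections. It does not increase $|S+S|$, because $|U+V|\geq|U|+|V|-1$ for finite non empty $U,V\subset\Z$, with equality for initial segments.

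After compressing once in each direction, $S\subset\{0,\dots,M-1\}^{d+1}$. Any further compression which changes $S$ decreases the sum of the coordinates of its elements. So we may assume that $S$ is stable under lowering a positive coordinate by one.

Let $\omega(z)$ be the number of non zero coordinates of $z\in S$. If $z'$ is obtained by lowering some of them by one, then $z+z'\in S+S$, and the sum determines both $z$ and $z'$. Hence $\sum_{z\in S}2^{\omega(z)}\leq2^b|S|$, and at least half of the elements of $S$ have $\omega(z)\leq b+1$. Each of these is a sum of $b+1$ vectors in $\{0,\dots,M-1\}^{d+1}$ with at most one non zero coordinate, and there are at most $(d+1)M$ such vectors.
\end{proof}

We also need Pl\"unnecke's inequality (see \cite{P}): if $S,T$ are finite non empty subsets of an abelian group and $|S+T|\leq\alpha|T|$, then $|S+S|\leq\alpha^2|T|$.

\begin{proposition}\label{prop: chain}
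Let $(x,y)$ be either $(x_0,x_m)$ or $(x_m,x_0)$. Let $e\geq2$ be an integer, $P=2^e$ and $d=40e-1$. Assume $P\geq(m+1)\lambda$ and $w\geq(m+1)P^{d+1}$. Then there is no chain of algebraically closed fields $E_0\supset\dots\supset E_d\supset F$ such that, for all $j$ and all $i$,
$$\rk_{E_j}(y)\leq P^j<\rk_{E_j}(x)\leq P\cdot\rk_{E_j}(y),\qquad\rk_{E_j}(x_i)\leq\rk_{E_j}(x).$$
\end{proposition}
\begin{proof}
Suppose that the chain exists. Then $\rk_{E_j}(x)\leq P^{j+1}$ and $\rk_{E_j}(y)\geq P^{j-1}$, and Lemma \ref{lemma: tensor rank} gives $\rk_{E_j}(x\otimes y)\leq P\cdot\rk_{E_j}(x)$. So the sets of Lemma \ref{lemma: exponents} satisfy
$$|\Lambda_j|\leq P^{j+2}/P^{j-2}=P^4,\qquad|S+T|\leq P|S|\leq P^2|T|.$$
By Pl\"unnecke's inequality $|S+S|\leq P^4|T|\leq2^{4e}|S|$. Since $d+1\leq P^4$, Lemma \ref{lemma: compression} gives
$$2^{40e^2-e}=P^d<|S|\leq2^{1+8e(4e+1)},$$
which is false for $e\geq2$.
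\end{proof}

\subsection{Two independent subfields}
The second consequence of sparsity concerns a field over which $x_m$ has much larger rank than $x_0$, and a field over which $x_0$ has much larger rank than all the other vectors.

\begin{proposition}\label{prop: grid}
Let $H,D\supset F$ be algebraically closed fields which are free over $F$. Put
$$r_0=\rk_H(x_0),\qquad r_1=\sum_{i=1}^m\rk_D(x_i),$$
and assume $5\lambda r_0r_1\leq w$. Then either $\rk_H(x_m)\leq2\lambda r_0$ or $\rk_D(x_0)\leq2\lambda r_0r_1$.
\end{proposition}
\begin{proof}
Suppose that both inequalities fail, and put $\mu_0=2\lambda r_1$, $\mu_1=2\lambda r_0+1$. We construct $\mu_0\mu_1$ independent solutions in a small subspace, by taking conjugates of $\xi$ twice.

Let $M$ be the algebraic closure of the field generated by $H$, $D$ and $\xi$. Choose $\mu_1$ embeddings of $M$ in $\Omega$ over $H$ whose images $M_j$ are jointly free over $H$. Denote by $D_j$ and $\xi^j=(x_0^j,\dots,x_m^j)$ the images of $D$ and $\xi$. All the $x_0^j$ lie in $\Pi=\langle x_0\rangle_H$. The vector $x_m^j$ has rank $\rk_H(x_m)\geq\mu_1$ over $HM_1\cdots M_{j-1}$, so it is not in the span of the previous ones. Hence $x_m^1,\dots,x_m^{\mu_1}$ are linearly independent.

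The field $D_j$ is free from $H$ over $F$, and $M_j$ is free from the other $M_i$ over $H$. By transitivity $H,D_1,\dots,D_{\mu_1}$ are jointly free over $F$. By transitivity again, $M_j$ is free over $F$ from the compositum of the $D_i$ with $i\neq j$. Let $D'$ be the algebraic closure of $D_1\cdots D_{\mu_1}$. Then $M_j$ and $D'$ are free over $D_j$, and so
$$\rk_{D'}(x_0^j)=\rk_D(x_0)>\mu_0r_0.$$
All the vectors $x_l^j$ with $l\geq1$ lie in one subspace $\Sigma$, defined over $D'$, of dimension at most $\mu_1r_1$.

Now choose $\mu_0$ embeddings of $D'M_1\cdots M_{\mu_1}$ in $\Omega$ over $D'$ whose images are jointly free over $D'$. Denote by $\Pi^i$ and $\xi^{ij}$ the images of $\Pi$ and $\xi^j$ under the $i$-th embedding. All the embeddings fix $F$, so the $\xi^{ij}$ are solutions of $G$. Their vectors lie in $A=\Sigma+\sum_i\Pi^i$, and
$$\dim A\leq\mu_1r_1+\mu_0r_0=4\lambda r_0r_1+r_1\leq w.$$
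The rank of $x_0^{ij}$ over the field generated by $D'$ and the first $i-1$ images is greater than $\mu_0r_0$. Therefore $x_0^{ij}\notin\Pi^1+\dots+\Pi^{i-1}$.

Given $(i,j)$, we can thus choose linear forms $u_0,\dots,u_m$ with $u_l(x_l^{ij})\neq0$, such that $u_0$ vanishes on $\Pi^1+\dots+\Pi^{i-1}$ and $u_m$ vanishes on the $x_m^{ij'}$ with $j'\neq j$. The polynomial $\prod_lu_l(x_l)^{a_l}$ is not zero at $\xi^{ij}$, and it vanishes at all the other $\xi^{i'j'}$ with $i'\leq i$. So the vectors $v(\xi^{ij})$ are linearly independent. Their number is
$$\mu_0\mu_1=4\lambda^2r_0r_1+2\lambda r_1>\lambda\dim A,$$
against the sparsity of $G$.
\end{proof}

\section{The main results and the subfields attached to a rational curve}\label{sec: main}

We now go back to the varieties $X_{G,q}$, and state the precise versions of Theorems \ref{thm intro: curves} and \ref{thm intro: threshold}.

\begin{theorem}\label{thm: curves}
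Let $L$ be a positive integer, and put
$$\ell=\lceil\log_2(4mL)\rceil,\qquad R=2^{m^6(16\ell)^4}.$$
Assume $c\geq R$ and $n\leq Lc$. There exist a dense open set $\mathcal U$ of systems and an integer $q_0$ such that, for $G\in\mathcal U(k)$ and $q\geq q_0$, every rational curve on $X_{G,q}$ lies in a linear subspace of dimension less than $R$.
\end{theorem}

\begin{corollary}\label{cor: threshold}
There exists $\varepsilon>0$, depending only on $m$, with the following property. Let $c$ be large and
$$c+2\leq n\leq c\,\exp\big(\varepsilon(\log c)^{1/4}\big).$$
Then, for all large $q$, the general complete intersection of $c$ hypersurfaces with profile $a$ in $\PP^{n-1}$ is not unirational. In particular $u_a(c)\geq c\exp(\varepsilon(\log c)^{1/4})$.
\end{corollary}

\subsection{Proof of Theorem \ref{thm: curves}}
\subsubsection{Strategy of the proof}
We set
$$\lambda=2L,\qquad C_0=2^\ell,\qquad C_1=2^{40m^2\ell^2},\qquad B=2^{64000\,m^6\ell^4},\qquad w=(m+2)B.$$
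Then $C_0\geq2m\lambda$ and $2(m+1)w\leq R\leq c$, so Lemma \ref{lemma: sparse} provides the open set $\mathcal U$.

If the statement is false, there is a sequence $(q_\nu,G_\nu,x_\nu)_{\nu\in\N}$ with $q_\nu\to\infty$, $G_\nu\in\mathcal U(k)$ and $x_\nu\in k[s]^n$, such that $x_\nu$ parametrizes a curve on $X_{G_\nu,q_\nu}$ and $\rk_k(x_\nu)\geq B$. Passing to a subsequence, we assume that $\rho=\rk_k(x_\nu)$ is constant. The limit of the sequence is a solution of a sparse system over a field with two chains of subfields. We will use Proposition \ref{prop: chain} to find a large jump of the rank along each chain. Together, the two jumps will contradict Proposition \ref{prop: grid}.

\subsubsection{Construction of the two chains}
Fix a non principal ultrafilter on $\N$, and let $K$, $k^*$, $\Z^*$ be the ultrapowers of $k(s)$, $k$, $\Z$. Statements about components are meant to hold for all $\nu$ in a set of the ultrafilter. An element of $\Z^*$ is called \emph{infinite} if it is greater than every integer. The element $\kappa=(\log_pq_\nu)$ is infinite, and the $q_\nu$-th power maps define an endomorphism $\sigma$ of $K$. The system $G=(G_\nu)$ lies in $\mathcal U(k^*)$, so it is $(\lambda,w)$-sparse. The vector $x=(x_\nu)\in K^n$ gives its solution
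$$\xi=(x,\sigma x,\dots,\sigma^mx).$$

For $\theta=(\theta_\nu)\in\Z^*$, let $K_\theta\subset K$ be the ultraproduct of the fields $k(s^{Q_\nu})$, where $Q_\nu=p^{\max(\theta_\nu,0)}$. Thus $\sigma K=K_\kappa$. The degree of a rational function is its number of poles on $\PP^1$, counted with multiplicity. We define
$$D_\theta=\bigcup_{N\in\N}K_{\theta-N},\qquad H_\theta=\bigcup_{N\in\N}\big\{(h_\nu)\in K:\ \deg h_\nu\leq Np^{-\theta_\nu}\big\}.$$
These are subfields of $K$ which contain $k^*$, and both decrease as $\theta$ increases.

\begin{lemma}\label{lemma: fields}
The field $K$ is a regular extension of each $D_\theta$ and of each $H_\theta$. If $E$ is $K_{\theta'}$ or $D_{\theta'}$, then $H_\theta$ and $E$ are linearly disjoint over their intersection.
\end{lemma}
\begin{proof}
If $\theta$ is not infinite, then $D_\theta=K$. If $\theta$ is infinite, then $D_\theta$ is perfect. In this case an element of $K$ algebraic over $D_\theta$ is separable over some $K_{\theta-N}$. Since the extensions $k(s)/k(s^{p^i})$ are purely inseparable, it lies in $K_{\theta-N}$. So $K/D_\theta$ is regular.

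If $\theta$ is infinite, then $H_\theta=k^*$ is algebraically closed. Otherwise $s\in H_\theta$. A root in $k(s)$ of a monic polynomial has degree at most the sum of the degrees of the coefficients, so $H_\theta$ is algebraically closed in $K$. Writing a fraction $u/v$ as $uv^{p-1}/v^p$, one sees that $H_\theta=H_\theta^p(s)$. Since $s\notin K^p$, the extension $K/H_\theta$ is separable, hence regular.

Let $h_1,\dots,h_r\in H_\theta$ be linearly dependent over $K_{\theta'}$. After multiplying them by a common element of $H_\theta$, we assume that their components are polynomials of degree at most $Np^{-\theta_\nu}$. In each component write $h_j=\sum_{0\leq i<Q}s^ih_{ij}$ with $h_{ij}\in k[s^Q]$, where $Q=p^{\max(\theta'_\nu,0)}$. The elements $1,s,\dots,s^{Q-1}$ are a basis of $k(s)$ over $k(s^Q)$, so the matrix $(h_{ij})$ has rank less than $r$. By Cramer's rule its kernel contains a non zero vector with entries in $k[s^Q]$ of degree at most $rNp^{-\theta_\nu}$. Hence the $h_j$ are dependent over $H_\theta\cap K_{\theta'}$. The case of $D_{\theta'}$ follows by taking the union.
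\end{proof}

In particular, replacing $D_\theta$ or $H_\theta$ by its algebraic closure does not change the rank of a vector with coordinates in $K$. We consider the non decreasing functions
$$f(\theta)=\rk_{D_\theta}(x),\qquad g(\theta)=\rk_{H_\theta}(x).$$

\begin{lemma}\label{lemma: shift}
\begin{enumerate}
\item For $j\geq0$ one has $\rk_{D_\theta}(\sigma^jx)=f(\theta-j\kappa)$ and $\rk_{H_\theta}(\sigma^jx)=g(\theta+j\kappa)$.
\item Let $\varphi$ be $f$ or $g$, and let $r$ be an integer with $1\leq r<\rho$. There exists $\theta$ such that $\varphi(\theta)\leq r<\varphi(\theta+\kappa)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $z\in K^n$ be non zero. If $\theta$ is infinite, then $\sigma D_\theta=D_{\theta+\kappa}$. Otherwise $D_\theta=K$ and $\sigma K\subset D_{\theta+\kappa}$. In both cases $\rk_{D_{\theta+\kappa}}(\sigma z)=\rk_{D_\theta}(z)$. Moreover $\sigma H_{\theta+\kappa}=H_\theta\cap K_\kappa$. Since $H_\theta$ and $K_\kappa$ are linearly disjoint over this field, $\rk_{H_\theta}(\sigma z)=\rk_{H_{\theta+\kappa}}(z)$. One concludes by induction on $j$.

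(2) The rank of $x_\nu$ over $k(s^{p^i})$ is $1$ for $i=0$, and it is $\rho$ when $p^i$ exceeds the degrees of the coordinates. Let $\theta_\nu$ be the largest $i$ for which it is at most $r$. Since $K_\theta\subset D_\theta$ and $D_{\theta+\kappa}\subset K_{\theta+1}$, we get $f(\theta)\leq r<f(\theta+\kappa)$.

For $g$, let $\theta_\nu$ be the largest integer such that the coordinates of $x_\nu$ satisfy $n-r$ linear relations, independent over $k(s)$, with coefficients of degree at most $p^{-\theta_\nu}$. It exists because there are $n-1$ independent relations over $k(s)$ and only $n-\rho$ over $k$. Then $g(\theta)\leq r$. The components of an element of $H_{\theta+\kappa}$ have degree at most $p^{-\theta_\nu-1}$, so $g(\theta+\kappa)>r$.
\end{proof}

\subsubsection{The jumps of the ranks}
\begin{lemma}\label{lemma: jump}
Let $\varphi$ be $f$ or $g$, and let $(C,C')$ be either $(C_0,C_1)$ or $(C_1,B)$. There exists $\theta$ such that
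$$C\varphi(\theta)\leq C'\qquad\mbox{and}\qquad C\varphi(\theta)<\varphi(\theta+\kappa).$$
\end{lemma}
\begin{proof}
Put $P=C^m=2^e$ and $d=40e-1$. In both cases $P^{d+1}=C'\leq B\leq\rho$. Suppose that $\varphi(\theta+\kappa)\leq C\varphi(\theta)$ whenever $C\varphi(\theta)\leq C'$. For $j=0,\dots,d$, Lemma \ref{lemma: shift} gives $\theta_j$ with $\varphi(\theta_j)\leq P^j<\varphi(\theta_j+\kappa)$. Applying our assumption $m$ times we obtain
$$\varphi(\theta_j)\leq P^j<\varphi(\theta_j+m\kappa)\leq P\varphi(\theta_j).$$
In particular the values $\varphi(\theta_j+m\kappa)$ increase strictly with $j$, and so do the $\theta_j$.

If $\varphi=f$, let $E_j$ be the algebraic closure of $D_{\theta_j+m\kappa}$; then $\rk_{E_j}(\sigma^ix)=\varphi(\theta_j+(m-i)\kappa)$. If $\varphi=g$, let $E_j$ be the algebraic closure of $H_{\theta_j}$; then $\rk_{E_j}(\sigma^ix)=\varphi(\theta_j+i\kappa)$. In either case the chain $E_0\supset\dots\supset E_d\supset k^*$ contradicts Proposition \ref{prop: chain}, applied to the pair $(x,\sigma^mx)$ in the first case and to $(\sigma^mx,x)$ in the second.
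\end{proof}

\subsubsection{Conclusion}
By Lemma \ref{lemma: jump} there exist $\theta$ and $\theta'$ such that
$$C_0g(\theta)\leq C_1,\qquad C_0g(\theta)<g(\theta+\kappa),\qquad C_1f(\theta')\leq B,\qquad C_1f(\theta')<f(\theta'+\kappa).$$
Let $H$, $D$ and $F$ be the algebraic closures of $H_{\theta-(m-1)\kappa}$, of $D_{\theta'+\kappa}$ and of their intersection. By Lemma \ref{lemma: fields}, $H$ and $D$ are free over $F$, and $G$ is defined over $F$. With the notation of Proposition \ref{prop: grid}, Lemma \ref{lemma: shift} gives $r_0\leq g(\theta)$ and $r_1\leq mf(\theta')$. Since $C_0\geq2m\lambda$, we have
$$2\lambda r_0\leq C_0g(\theta)<\rk_H(\sigma^mx),\qquad2\lambda r_0r_1\leq C_1f(\theta')<\rk_D(x),$$
and also $5\lambda r_0r_1\leq3B\leq w$. This contradicts Proposition \ref{prop: grid}. \qed

\subsection{Proof of Corollary \ref{cor: threshold}}
Put
$$\ell'=\left\lfloor\frac{(\log_2c)^{1/4}}{16\,m^{3/2}}\right\rfloor,\qquad L=\left\lfloor\frac{2^{\ell'}}{4m}\right\rfloor.$$
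For a suitable $\varepsilon=\varepsilon(m)>0$ and $c$ large, $L\geq\exp(\varepsilon(\log c)^{1/4})$. The constants of Theorem \ref{thm: curves} satisfy $\ell\leq\ell'$ and $R\leq c$. Let $c+2\leq n\leq Lc$, let $q\geq q_0$, and let $G\in\mathcal U(k)$ be general. By Lemma \ref{lemma: smooth}, $X=X_{G,q}$ is irreducible and spans $\PP^{n-1}$.

Suppose that $\psi:\mathbb A^N\dashrightarrow X$ is dominant. Then there are $n$ points in the domain of $\psi$ whose images span $\PP^{n-1}$. By Lagrange interpolation they lie in the image of a morphism $\mathbb A^1\to\mathbb A^N$. Its composition with $\psi$ gives a rational curve on $X$ whose span has dimension $n-1>R$, against Theorem \ref{thm: curves}. \qed

\begin{remark}{\rm
The same interpolation shows that, in the situation of Theorem \ref{thm: curves}, every unirational subvariety of $X_{G,q}$ spans a linear space of dimension less than $R$. The constants $R$ and $\varepsilon$ are explicit, but the ultraproduct gives no value for $q_0$. We do not know the true order of growth of $u_a(c)$, and we have no reason to think that the exponent $1/4$ is optimal.}
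\end{remark}

\section{The profile $1+t$}\label{sec: qbics}

For $q$-bics a system is a bilinear map $G:k^n\times k^n\to k^c$. We write $[u,v]=G(u,\sigma v)$, so that $X_{G,q}$ has equations $[x,x]=0$. We show that a linear number of variables is enough to pass a rational curve through any fixed number of points.

The matrices of corank at least $j$ have codimension $j^2$. So, if $G$ is general, every non trivial linear combination of $G_1,\dots,G_c$ has rank at least $n-c$. We assume this from now on.

\begin{lemma}\label{lemma: surjective}
Let $W\subset k^n$ be a subspace of codimension $\delta$. If $n\geq3c+2\delta$, then the map $\Phi:W\to k^c$, $v\mapsto[v,v]$, is surjective.
\end{lemma}
\begin{proof}
The differential of $\Phi$ at $v$ is $u\mapsto[u,v]$. It fails to be surjective if and only if some non trivial combination of the $G_i$ vanishes on $W\times\{\sigma v\}$. Each combination has rank at least $n-c-2\delta\geq2c$ on $W\times\sigma W$, and the combinations are parametrized by $\PP^{c-1}$. So the critical locus of $\Phi$ has codimension at least $c+1$.

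Every component of the cone $\Phi^{-1}(0)$ has codimension at most $c$. Hence it is not contained in the critical locus, and its codimension is exactly $c$. A general subspace of $W$ of dimension $c$ meets this cone only in the origin. The restriction of $\Phi$ to such a subspace is finite, and therefore surjective.
\end{proof}

\begin{proposition}\label{prop: interpolation}
Let $h\geq2$, $n\geq4h^2c$, and let $G$ be general. For every $q$, any $h$ distinct points of $X_{G,q}$ lie on a rational curve contained in $X_{G,q}$.
\end{proposition}
\begin{proof}
Let $P_1,\dots,P_h\in k^n$ represent the points. We choose, one after the other, vectors $v_{ij}$ for $i\neq j$ such that
$$[v_{ij},v_{ij}]=-[P_i,P_j],\qquad[v_{ij},z]=[z,v_{ij}]=0,$$
where $z$ ranges over the $P_l$ and the vectors already chosen. The conditions involving $z$ define a subspace of codimension at most $2c(h^2-1)$, so Lemma \ref{lemma: surjective} makes each choice possible.

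Take distinct $s_1,\dots,s_h\in k$ and polynomials $l_i\in k[s]$ with $l_i(s_j)=\delta_{ij}$, and put
$$x(s)=\sum_il_i^{q+1}P_i+\sum_{i\neq j}l_il_j^q\,v_{ij}.$$
Then $x(s_i)=P_i$. Since $[P_i,P_i]=0$, we have
$$[x,x]=\sum_{i\neq j}l_i^{q+1}l_j^{q(q+1)}\big([P_i,P_j]+[v_{ij},v_{ij}]\big)=0,$$
so $x(s)$ parametrizes the required curve.
\end{proof}

The proof works over every algebraically closed extension of $k$. Taking $h=2$, and recalling Corollary \ref{cor: threshold}, we obtain the following comparison.

\begin{corollary}
The number of variables which guarantees, for all $q$, that the general complete intersection of $c$ $q$-bic hypersurfaces is rationally connected is at most $16c$. For large $c$, the number which guarantees its unirationality is at least $c\exp(\varepsilon(\log c)^{1/4})$.
\end{corollary}

\begin{remark}{\rm
Proposition \ref{prop: interpolation} shows that the constant $R$ in Theorem \ref{thm: curves} must tend to infinity with $L$. For large $q$ all these varieties have ample canonical class, so they are not separably rationally connected. A smooth projective separably rationally connected variety contains rational curves through any number of general points. For this reason an obstruction of the present kind cannot apply to Fano complete intersections in characteristic zero.}
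\end{remark}

\end{document}
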